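\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Tiling polyhedra and four-space with acute simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every polyhedron in three-dimensional space has a face-to-face
triangulation in which all dihedral angles are acute. The construction also
works in the three-sphere, and from this we obtain an acute triangulation of
$\R^4$. Thus $\R^n$ has an acute triangulation exactly when $n\le4$.
\end{abstract}

\section{Problem definition}

Eppstein, Sullivan and \"Ung\"or~\cite{ESU} proved that $\R^3$ can be
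triangulated with acute tetrahedra. We extend their theorem to arbitrary
polyhedral domains, and to the largest possible dimension.

\begin{definition}
A \emph{triangulation} is a locally finite, face-to-face partition into
simplices. We call a simplex or a triangulation \emph{acute} when every
dihedral angle in it is smaller than $90^\circ$. A \emph{polyhedron} is a
finite union of convex polytopes.
\end{definition}

\begin{problem}\label{p:poly}
Does every polyhedron in $\R^3$ have an acute triangulation?
\end{problem}

\begin{problem}\label{p:four}
Does $\R^4$ have an acute triangulation?
\end{problem}

The answer to both questions is yes (Theorems~\ref{t:three} and~\ref{t:four}).
Sections~\ref{s:mot} and~\ref{s:back} describe the origin of the problems and
what was known. Section~\ref{s:good} gives a way to join acute simplices into
larger ones. Section~\ref{s:cons} contains the constructions, and
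Section~\ref{s:eval} discusses their limits.

\section{Motivation}\label{s:mot}

Acute meshes give discrete maximum principles for finite elements~\cite{CR} and
are useful in space-time meshing~\cite{ESU}. In these applications the domain
is prescribed, often together with internal interfaces, so a tiling of all of
space is not enough. Problem~\ref{p:poly} is the existence part of the first
problem in~\cite{ESU}. It is asked explicitly in~\cite{VHZG}, where it is noted
to be open even for tetrahedra.

Problem~\ref{p:four} concerns the only undecided dimension, and both answers
have been conjectured. K\v r\'\i\v zek~\cite{Kri} expected a negative one.
Kopczy\'nski, Pak and Przytycki~\cite{KPP} expected a positive one, and foresaw
that it would require understanding the three-dimensional and spherical cases
first. Our proof follows that order.

\section{Background}\label{s:back}

\subsection{Bounded domains}

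Burago and Zalgaller~\cite{BZ} showed that every polygon has an acute
triangulation. In space only special shapes had been treated. A slab was
triangulated in~\cite{ESU}. VanderZee, Hirani, Zharnitsky and Guoy~\cite{VHZG}
triangulated the cube, and Kopczy\'nski \emph{et al.}~\cite{KPP} independently
treated the cube and other Platonic solids; both groups used a computer.
Lotz~\cite{Lotz} recently proved that every simplex can be dissected into
orthoschemes. Those pieces have right angles and need not meet face to face.

\subsection{Higher dimensions}

There is no acute triangulation of $\R^n$ for $n\ge5$; see~\cite{Kri}, and
\cite{KPP} for a corrected proof. For $\R^4$ the best previous results are
negative: an acute triangulation cannot be periodic, and its dihedral angles
cannot be bounded away from $90^\circ$~\cite{KPP}.

\subsection{Methods}

The link between simplices and inverse $M$-matrices is developed
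in~\cite{Fie,BC}. Weighted Delaunay triangulations are described
in~\cite{Ede}. Our slab has the combinatorial pattern of the slab
in~\cite{ESU}, with new heights and with weights. As in~\cite{VHZG}, we advance
a front inward and finish with one central vertex. Nearly equilateral
triangulations of surfaces were built by Colin de Verdi\`ere and
Marin~\cite{CM}. We must also control the size of the triangles, and for this we
scatter the $5$--$7$ dislocations of crystallography, much as Kupferman and
Maor~\cite{KM} do in their continuum limit.

\section{Good simplices}\label{s:good}

\subsection{Acuteness tests}

A point $x$ with weight $w_x$ has \emph{power} $\pi_x(z)=|z-x|^2-w_x$ at $z$.
If $w_x>0$ we identify it with the open \emph{ball} $\{\pi_x<0\}$. Put
$G(x,y)=\frac12(w_x+w_y-|x-y|^2)$, and call $x,y$ \emph{orthogonal} if
$G(x,y)=0$. For every $z$,
\begin{equation}\label{e:G}
G(x,y)=(x-z)\cdot(y-z)-\tfrac12\bigl(\pi_x(z)+\pi_y(z)\bigr).
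\end{equation}

The \emph{center} of a weighted simplex is the point $p$ of its affine hull at
which all vertices $x_i$ have the same power, say $-\rho$. The simplex is
\emph{centered} if the barycentric coordinates $p_i$ of $p$ are positive. Let
$L_{ij}=\nabla\lambda_i\cdot\nabla\lambda_j$, where the $\lambda_i$ are the
barycentric coordinate functions. Acuteness means that $L_{ij}<0$ for $i\ne j$.
By~\eqref{e:G}, the matrix $G_{ij}=G(x_i,x_j)$ equals
$(x_i-p)\cdot(x_j-p)+\rho$. Hence $(GL)_{ik}=\delta_{ik}-p_k$, and for
$\rho\ne0$
\begin{equation}\label{e:inv}
(G^{-1})_{ij}=L_{ij}+p_ip_j/\rho,\qquad (G^{-1}\mathbf1)_i=p_i/\rho .
\end{equation}

\begin{definition}
A finite set of weighted points is \emph{good} if $G$ is positive definite and
$G^{-1}$ has positive row sums and nonpositive off-diagonal entries. It is
\emph{strictly good} if these entries are negative.
\end{definition}

\begin{lemma}\label{l:good}
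\textup{(a)} A good set spans an acute centered simplex, which is covered by
its balls. Its faces are good.

\textup{(b)} Adding a positive constant to all weights makes a good simplex
strictly good. Adding a large constant makes any acute centered simplex
strictly good.

\textup{(c)} A simplex with positive weights is centered if all $G_{ij}\ge0$
and $\sum_{j\ne i}G_{ij}/G_{jj}<1$ for each $i$.
\end{lemma}

\begin{proof}
(a) If $\sum\xi_i=0$ then $\xi^TG\xi=|\sum\xi_ix_i|^2$, so the points are
affinely independent. Also $\rho=\sum p_iG_{ij}p_j>0$, so \eqref{e:inv} gives
$p_i>0$ and $L_{ij}<0$. At $z=\sum\lambda_ix_i$ we have
$\sum\lambda_i\pi_{x_i}(z)=-\lambda^TG\lambda<0$, so the simplex is covered.
Deleting a vertex replaces $G^{-1}$ by a Schur complement, which preserves both
sign conditions.

(b) The constant is added to $\rho$, while $p$ and $L$ do not change.

(c) This is Kaykobad's criterion~\cite{Kay}. The map
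$t_i\mapsto1-\sum_{j\ne i}G_{ij}t_j/G_{jj}$ contracts the unit cube into its
positive part. Its fixed point gives a positive solution $\nu_j=t_j/G_{jj}$ of
$G\nu=\mathbf1$. By~\eqref{e:G}, the center has coordinates $\nu_j/\sum\nu_i$.
\end{proof}

We also use the following test. Let $e,a,b$ point along the three edges at a
vertex of a tetrahedron. Projecting along $e$ shows that the dihedral angle at
$e$ is acute if and only if
\begin{equation}\label{e:test}
(a\cdot b)\,|e|^2>(e\cdot a)(e\cdot b).
\end{equation}

\subsection{Gabriel simplices and joins}

A simplex is \emph{Gabriel} in a set $X$ of weighted points if every other
point of $X$ has power greater than $-\rho$ at its center. It is then a lower
face of the convex hull of the lifted points $(x,|x|^2-w_x)$, so Gabriel
simplices always meet face to face. Consequently, finitely many full-dimensional
Gabriel simplices in a convex body triangulate it as soon as their boundary
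modulo~$2$ triangulates its boundary.

Suppose Gabriel simplices triangulate a convex set. By the usual duality with
power diagrams~\cite{Ede}, the vertices of least power at any point span a
simplex. The power cell of an interior simplex is the convex hull of the
centers of the maximal simplices containing it. The next lemma is a weighted
form of an observation of Rajan~\cite{Raj}.

\begin{lemma}\label{l:convex}
In a triangulation of a closed convex set by acute centered simplices, every
simplex is Gabriel.
\end{lemma}

\begin{proof}
All faces are centered, by Lemma~\ref{l:good}(a,b). Let $\sigma$ have center
$p$, and interpolate the values $\pi_y(p)$ linearly on each simplex. Up to an
affine term this function does not depend on $\sigma$. It equals $-\rho$ on
$\sigma$, and it is larger at each $y$ for which $\sigma\cup\{y\}$ is a simplex,
because that simplex is centered. Taking $\sigma$ of codimension one shows that
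the function is convex. For any $\sigma$, its minimum is therefore attained
exactly on $\sigma$.
\end{proof}

\begin{lemma}\label{l:join}
Suppose $G(x,y)\le0$ for all $x\in X$ and $y\in Y$. Let $\sigma$ be good and
Gabriel in $X$, and let $\tau$ be good and Gabriel in $Y$; one of them may be
empty. If all vertices of $\sigma$ are orthogonal to all vertices of $\tau$,
then $\sigma\cup\tau$ is good and Gabriel in $X\cup Y$.
\end{lemma}

\begin{proof}
The matrix of $\sigma\cup\tau$ is block diagonal, so the union is good. By
\eqref{e:G} and~\eqref{e:inv}, a good simplex is Gabriel exactly when
$\sum_i\nu_iG(x_i,v)<1$ for every other point $v$, where $\nu=G^{-1}\mathbf1$.
For $\sigma\cup\tau$ this sum splits into the sums for $\sigma$ and for $\tau$.
One is less than $1$ and the other is at most $0$.
\end{proof}

\section{Constructions}\label{s:cons}

We first build a slab that tolerates an irregular base, and then show that
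curved surfaces carry suitable bases. With these two tools we fill a
tetrahedron from its boundary inward. Dimension four follows quickly.

\subsection{A slab over an irregular base}

Let $T$ be a triangulation of the plane with edge lengths in $[2,2.4]$. Place
the following points, together with their mirror images in the plane at height
$5/2$. Here $R$ is the circumradius of the triangle concerned.
\begin{center}
\begin{tabular}{|c|l|c|c|}
\hline
type & above each & height & weight\\ \hline
$V$ & vertex & $0$ & $3$\\
$W$ & circumcenter & $3/2$ & $R^2-3/4$\\
$U$ & vertex & $2$ & $1$\\
$B$ & edge midpoint & $5/2$ & $3/4$\\ \hline
\end{tabular}
\end{center}
Take the prism of height $5/2$ over a triangle of $T$ and cut off its three top
corners along the triangles $UBB$. The side faces become pentagons. Cone each
pentagon from its point at height $3/2$ above the edge midpoint, and then cone
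the truncated prism from $W$. Merge the pieces on the two sides of each pentagon
in pairs, and merge each top corner with its mirror image. This triangulates
$\R^2\times[0,5]$ with tetrahedra of seven types:
\[
VVVW,\quad BBBW,\quad UWBB,\quad VVWW,\quad VUWW,\quad UBWW,\quad BBUU.
\]
Both faces of the slab are copies of $T$, so slabs can be stacked.

\begin{lemma}\label{l:slab}
All these tetrahedra are acute and centered.
\end{lemma}

\begin{proof}
Let a triangle of $T$ have squared half-sides $x,y,q\in[1,1.44]$ and opposite
angles $X,Y,A$. Every angle exceeds $49^\circ$ and has cosine at least $0.28$.
Let $d$ be the distance from the circumcenter to the first side. For fixed $x$
the angle $X$ is least when $y=q=1.44$, so
\[
d^2=R^2-x\le\frac{1.44^2}{1.44-x/4}-x<\frac34 .
\]
As in any triangle, $R^2\ge\frac49(x+y+q)$. For adjacent vertices we compute
\begin{gather*}
G(V,W)=G(V,U)=G(U,W)=0,\qquad G(V,V')=3-2x,\\
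G(U,B)=\tfrac14(3-2x),\qquad G(B,B')=\tfrac14(3-2q),\qquad
G(W,B)=\tfrac12(x-1).
\end{gather*}
For all these pairs $0\le G_{ij}/G_{jj}\le\frac13$. The upper bound is strict
for $W,B$, since $G(W,B)\le0.22$ and
$G(W,B)/w_W\le18(x-1)/(16x+5)$. By Lemma~\ref{l:good}(c), the first three types
are centered.

For acuteness, put the vertex with angle $A$ at the origin. Let $\beta,\beta'$
be the adjacent midpoints and $O$ the circumcenter. Then
$O\cdot\beta=|\beta|^2=x$, $O\cdot\beta'=|\beta'|^2=y$, and
$m:=\beta\cdot\beta'=(x+y-q)/2$.

\emph{Type $VVVW$.} The apex projects inside the base, so the dihedral angles at
the base are acute. At a lateral edge, \eqref{e:test} reads
$m(R^2+\frac94)>xy$, or equivalently $\frac94\cos A>R^2\cos X\cos Y$. The left
side is at least $0.63$. The right side is at most $q/(2+2\cos A)\le0.5625$.

\emph{Type $BBBW$.} The three vectors from $W$ have pairwise inner product
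$k=1-R^2\cos X\cos Y\cos A\in(0,1)$. With the positive weights $k$ at $W$ and
$|WB|^2-k$ at each $B$, the vertices would be mutually orthogonal, hence good.
So the tetrahedron is acute.

\emph{Type $UWBB'$.} The edge vectors at $U$ are $(O,-\frac12)$,
$(\beta,\frac12)$ and $(\beta',\frac12)$. Up to exchanging $B$ and $B'$,
test~\eqref{e:test} gives four inequalities:
\begin{align*}
UW:&\quad (m+\tfrac14)(R^2+\tfrac14)>(x-\tfrac14)(y-\tfrac14),\\
UB':&\quad (x-\tfrac14)(y+\tfrac14)>(y-\tfrac14)(m+\tfrac14),\\
BB':&\quad q/2>(x-m)(y-m),\\
BW:&\quad (x-m)(1+d^2)>(y-m)/2.
\end{align*}
With $s=(x+y)/2$, the first follows from $1.58(s-0.47)>(s-\frac14)^2$. In the
second, the worst case is $q=x=1$, which leaves
$\frac34(y+\frac14)>(y-\frac14)(\frac y2+\frac14)$. Both of these quadratic
inequalities hold at $1$ and $1.44$, and so in between by concavity. The third
holds because the factors on the right sum to $q<2$. For the fourth,
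$(y-m)/(x-m)=\tan Y/\tan X$ and $d\ge\cot X$, so it is enough that
$2(\tan X+\cot X)\ge4>\frac{24}7\ge\tan Y$.

\emph{The other four types.} Each has an edge $EE'$, namely $WW'$ or $UU'$,
that crosses perpendicularly at a point $H$ a plane containing the other two
vertices $P,Q$. By~\eqref{e:test}, such a tetrahedron is acute if $HPQ$ is
acute and $|HE||HE'|<D^2$, where $D$ is the distance from $H$ to the line $PQ$.
It is centered if $HPQ$ is centered when $H$ has weight
$w_E-|HE|^2=w_{E'}-|HE'|^2$.

For $WW'$ this weight is $x-\frac34$, and $G(H,\cdot)=G(W,\cdot)$ at $P$ and
$Q$. Lemma~\ref{l:good}(c) applies to $HVV'$, $HVU$ and $HUB$. The first triangle
is isosceles with height $\frac32$ and half-base at most $1.2$. The second has
mutually orthogonal vertices. The third is isosceles with base $1$ and longer
legs. So all three are acute. The values of $D^2$ are $\frac94$, $x$ and
$x/(x+\frac14)$, all at least $0.8$, whereas $|HW||HW'|<\frac34$.

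For $UU'$, the triangle $HBB'$ is similar to a triangle of $T$ and has equal
weights. Finally $D>\sin49^\circ>\frac12=|HU|=|HU'|$.
\end{proof}

\subsection{Nearly uniform triangulations of surfaces}

Let $\mathcal K_0$ be the set of triangles with all sides in $(1,1.2)$. Let
$\mathcal K_1\supset\mathcal K_0$ be the set with all angles in
$(44^\circ,74^\circ)$ and perimeter in $(2,5)$. Write $\mathcal K$ for either
set; with labeled sides, each is contractible. Let $a_1,a_2,a_3$ be the side
vectors of a unit equilateral triangle, and $\Lambda$ the lattice they generate.
A \emph{frame} is an orientation-preserving linear map $E$ from $\R^2$ to a
Euclidean plane. It is \emph{admissible} if the vectors $Ea_i$ form a triangle
in $\mathcal K$.

We define a surface $\mathcal D$, the \emph{dislocation}, from pieces of the
equilateral tiling. Start with two triangles $PQA$ and $PQA'$. Attach a
half-strip of triangles to each of the four outer sides, with its $60^\circ$
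corner at $P$ or $Q$. Fill the gaps with $60^\circ$ sectors, one each at
$P,A,A'$ and three at $Q$. Then $P$ has valence five, $Q$ has valence seven, and
all other vertices have valence six. Away from $PQ$ there is a developing map
$u$ onto the equilateral tiling. It is multivalued: going once around $PQ$ adds
a unit vector $a\in\Lambda$. By rotating $u$ we may prescribe $a$.

\begin{lemma}\label{l:disl}
For every admissible $E$ there is a homeomorphism $\psi:\mathcal D\to\R^2$,
smooth with admissible derivative on each triangle, such that
$d(u\circ\psi^{-1})=E^{-1}+O(1/|z|)$ as $|z|\to\infty$. The estimate is uniform
for $E$ in compact sets.
\end{lemma}

\begin{proof}
We begin with a map that is affine on each piece. Give $PQA$ and $PQA'$ the
angles $70^\circ,52^\circ,58^\circ$ in this order, with $PA=1$. Then
$QA\approx1.1925$ and $PQ\approx1.0762$. Give the other three angles at $P$ the
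value $220^\circ/3$, and the rays from $P$ step length $1$. Give the other five
angles at $Q$ the value $51.2^\circ$, and its rays step length $1.16$. The sector
at $A$ is left with angle $220^\circ/3+51.2^\circ-58^\circ$ and steps $1$ and
$1.16$. To four decimals, the remaining side lengths are $1.1943$ in the pieces
at $P$, $1.0169$ in the strips at $Q$, $1.0024$ in the sectors at $Q$, and
$1.1924$ in the sectors at $A,A'$. After scaling by $1.002$, every triangle is
in $\mathcal K_0$.

The ten unbounded pieces carry ten frames, and neighboring frames agree on their
common ray. We deform them, keeping them admissible and keeping this agreement.
First move the six sector angles linearly to $60^\circ$ with the steps fixed.
The third side is monotone in the angle and ends between the two steps, so it
stays in $(1,1.2)$. Next move all steps to $1.1$. Meanwhile keep the other two
side lengths in each strip fixed, and afterwards move them to $1.1$. Now all ten
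frames coincide, and we move them together to $E$.

At time $s\in[0,1]$ the frames integrate to a multivalued map $\Phi_s$ with some
period $m_s$, where $m_0=0$. Let $(r,\theta)$ be polar coordinates of the initial
map. Put $\psi=\Phi_s-m_s\theta/2\pi$, where $s=s(r)$ is zero up to a large
radius and then increases to $1$ with $r\,s'(r)$ uniformly small. The derivative
of this expression in $s$ is $O(r)$, and $d\theta=O(1/r)$. So $d\psi$ is as close
as we like to $d\Phi_s$, and is admissible. The map $\psi$ is a proper local
homeomorphism of planes, hence a homeomorphism. Far out it equals
$E(u-a\theta/2\pi)$ plus a constant, which gives the estimate. For $E$ in a
compact set, the paths can be chosen with uniform bounds.
\end{proof}

\begin{lemma}\label{l:surf}
Let $\Sigma$ be a compact surface made of finitely many smooth Riemannian disks
with corners, its faces, glued isometrically along arcs. Suppose either that
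\begin{itemize}
\item[\textup{(a)}] all face angles lie in $[90^\circ,180^\circ)$, and
$\mathcal K=\mathcal K_1$; or that
\item[\textup{(b)}] all face angles lie in $[105^\circ,137^\circ]$, and
$\mathcal K=\mathcal K_0$.
\end{itemize}
Then for a sequence $\eps\to0$ there are triangulations of $\Sigma$, refining its
faces and arcs, in which every triangle magnified by $1/\eps$ is within $o(1)$
of a flat triangle in $\mathcal K$. The arcs are cut into pieces of length
$(1.1+o(1))\eps$.
\end{lemma}

\begin{proof}
\emph{Step 1: curved triangles.} A \emph{cut} is a smooth arc across a face that
divides the boundary angle at each end in the ratio $2:1$, with the two smaller
angles on opposite sides of the arc. We then snip off each smaller angle as a
curved triangle whose other two angles are $60^\circ$. Each of the two remaining
pieces has three new corners.

First make a cut from every corner larger than $146^\circ$ to a smooth boundary
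point. Further cuts between smooth boundary points split an $n$-gon into a
$(j+3)$-gon and an $(n-j+3)$-gon, for any $0\le j\le n$. Take $j=4$ if $n\ge8$,
$j=2$ if $2\le n\le4$, and $j=0$ if $n\le1$. Eventually only $n=5,6,7$ remain.
Divide each such piece into $n$ curved triangles by spokes that leave an interior
point at equal angles and bisect the corners.

Assign a continuous \emph{spacing} $\ell$ to each arc. It is $1.1$, except on
spokes in case~(b). There it runs monotonically from $1.01$, $1.1$ or $1.19$ at
the hub, for $n=5,6,7$ respectively, to $1.19$ at a corner of at most $120^\circ$
or $1.01$ at a larger corner. At each corner of each curved triangle, the two
tangent vectors of length $\ell$ now span a triangle in $\mathcal K$. In
case~(a) it is isosceles with apex angle in $[45^\circ,73^\circ]$. In case~(b)
the law of cosines puts the square of its third side in $[1.03,1.42]$.

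\emph{Step 2: frames.} On each curved triangle we choose a continuous admissible
frame field $E$ such that $Ea_i$ is the tangent vector of length $\ell$ along the
$i$th side. The corners were settled in Step~1. Along a side, interpolate the
angles in case~(a) and the other two lengths in case~(b). The frames that take
$a_i$ to a positive multiple of a given vector form a convex set. So this
boundary field is homotopic to the derivative of a diffeomorphism from the
equilateral triangle. Since $\mathcal K$ is contractible, the field extends
admissibly to the interior.

\emph{Step 3: integration.} Subdivide each curved triangle into a grid of cells
whose diameters and inradii are of order $\delta$. In this step $o(1)$ refers to
$\delta\to0$. Perturb $\ell$ by $o(1)$ so that $\int ds/\ell$ is rational between
consecutive grid points on each arc, counting the grid points from both sides.
On the grid edges of one curved triangle, define a multivalued map $u$ with
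$du=E^{-1}+o(1)$ and with vertex values in $\mathbb Q\Lambda$. Along the $i$th
side take exactly $du=a_i\,ds/\ell$.

Consider one cell, in coordinates that are isometric up to $o(1)$, and freeze
$E$ at a point of it. The period of $u$ around the cell is $b_1a_1+b_2a_2$, where
the $b_k$ are rational and $o(\delta)$. Choose two disks in the cell, with
centers $z_k$, whose radii and distances from each other and from the boundary
are of order $\delta$. In the $k$th disk, let $u$ be the map of
Lemma~\ref{l:disl}, with domain and range scaled by $|b_k|$ and with period
$b_ka_k$. If $b_k=0$, let it be affine with derivative $E^{-1}$. The function
\[
u-E^{-1}z-\sum_k b_ka_k\arg(z-z_k)/2\pi
\]
is single-valued, with derivative $o(1)$, on the two circles and on the cell
boundary. After adding suitable rational constants to $u$ in the disks, it is
$o(1)$-Lipschitz on the union of these curves. Extend it with Lipschitz constant
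$o(1)$. This defines $u$ on the whole cell, with $du=E^{-1}+o(1)$ outside the
disks.

Choose $N$ clearing all denominators, put $\eps=1/N$, and pull back by $u$ the
equilateral tiling with vertices $\eps\Lambda$. All periods lie in $\eps\Lambda$.
The arcs and the edges of the dislocations lie on lattice lines, and the two
sides of an arc subdivide it identically. So we get a triangulation of $\Sigma$.
It has the stated shapes if $N$ grows fast enough as $\delta\to0$.
\end{proof}

\subsection{Filling a polyhedral complex}

Let $\M$ be $\R^3$ or the unit sphere $S^3\subset\R^4$. On the sphere, cells are
cut out by pointed convex polyhedral cones, and a simplex is identified with its
radial projection. There we use only balls with $w_x=|x|^2-1$. Then
$\pi_y(p)=|p|^2-2p\cdot y+1$, so a good Gabriel simplex is a face, not containing
$0$, of the convex hull of $0$ and all the vertices. In particular the radial
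projections also meet face to face. In both geometries, if $z\in\M$ lies on the
spheres of some balls $x_i$, their normals $z-x_i$ are tangent to $\M$ and have
Gram matrix $G$, by~\eqref{e:G}.

We start from a finite polyhedral complex in $\M$, which we may assume
simplicial, and cover it with balls.

\paragraph{Fronts.}
Suppose the boundary of a tetrahedral cell $\Delta$ is already covered. The
uncovered part $\Omega$ of $\Delta$ is the \emph{cavity}, and
$\Sigma=\partial\Omega$ is the \emph{front}. Let $S$ be a triangulated two-sphere
made of good Gabriel simplices. We say $\Sigma$ is \emph{dual} to $S$ if, for each
$z\in\Sigma$, the balls whose spheres pass through $z$ form a simplex of $S$, and
each triangle of $S$ arises from exactly one $z$.

Let $\Sigma_\sigma$ be the part of $\Sigma$ lying on all spheres of
$\sigma\in S$. The normals are independent, so this is a corner point, an arc or
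a disk according as $\sigma$ is a triangle, an edge or a vertex. Thus $\Sigma$ is
a sphere with the cell structure dual to $S$. The \emph{crease} along an arc is
the constant angle between the two normals, and it is at most $90^\circ$. At a
corner the directions of the arcs have Gram matrix $G^{-1}$, so all face angles
lie in $[90^\circ,180^\circ)$.

\paragraph{Layers.}
We add balls in \emph{layers}, each depending on a small scale $\eps$. The
members of a layer $Y$ are first placed at uncovered points of $\M$, with weights
of order $\eps^2$. For a fixed $c>0$, they are at least $c\eps$ from each other
and from every old ball on whose sphere they do not lie. The old spheres through
a member $y$ form a good simplex $\sigma$, possibly empty. By the implicit
function theorem we can move $y$ by $O(\eps^2)$, within the span of its cell, so
that $\pi_x(y)=w_y$ for $x\in\sigma$, and $|y|^2-1=w_y$ in the spherical case.
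Then $G(x,y)=\frac12(w_y-\pi_x(y))$ is zero for $x\in\sigma$ and negative for all
other old $x$. So Lemma~\ref{l:join} applies.

A layer inside $\Delta$ carries a complex with edges of length $O(\eps)$. This is
either a triangulation $S'=S''$ of $\Sigma$ refining its cells, or a triangulated
shell between such an $S'$ and an inner sphere $S''$. We require:
\begin{itemize}
\item[(L1)] its simplices are strictly good, and Gabriel in $Y$;
\item[(L2)] the new front is dual to $S''$.
\end{itemize}
Along with the layer we add all tetrahedra $\sigma\cup\tau$, where $\sigma\in S$
and $\tau$ is a maximal simplex of $S'$ in $\Sigma_\sigma$. They are good and
Gabriel, and old simplices remain Gabriel. Their boundary modulo~$2$ is $S+S'$.
Indeed, a facet of $\tau$ is either shared with another simplex in
$\Sigma_\sigma$, or lies in exactly one $\Sigma_{\sigma\cup\{x\}}$, and this
pairs all triangles that have both old and new vertices. So the layer replaces
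$S$ by $S''$ as the inner boundary of the triangulated region.

To check (L1) and (L2), magnify by $1/\eps$ about arbitrary base points and pass
to a subsequential limit. This is a configuration in $\R^3$ in which the old
cavity is a trihedral cone, a wedge, a half-space or all of space. Both conditions
involve only distances $O(\eps)$. Both are stable under small perturbations,
since they consist of strict inequalities and transversal intersections. Hence
\emph{if they hold in every limit, they hold for small $\eps$.}

\begin{lemma}\label{l:skel}
The two-skeleton of the complex has a triangulation by good Gabriel simplices for
which the front in each tetrahedral cell $\Delta$ is dual to the triangulation of
$\partial\Delta$.
\end{lemma}

\begin{proof}
Put small disjoint balls at the vertices, each meeting only the cells incident to
its vertex. Cut the uncovered part of each edge into equal pieces of length
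$(1+o(1))\eps$, and use the division points as a layer with weights $\eps^2$.
The pieces are strictly good and Gabriel. Joining the end points to the vertices
triangulates the edge.

The uncovered part of a triangular cell is now a disk with one arc for each ball
on its boundary, and with angles in $[90^\circ,180^\circ)$. Triangulate it by
Lemma~\ref{l:surf}(a), at a much smaller scale $\eps$, with weights $C\eps^2$.
Every limit is an acute triangulation of a convex set with equal weights. So
(L1) holds for large $C$, by Lemmas~\ref{l:good} and~\ref{l:convex}. The joins
described above, taken one dimension lower, triangulate the cell.

If the scales decrease fast enough, any balls with a common point belong to one
closed triangular cell. At a point of the front, the balls through it have least
power, so they form a simplex of that cell's triangulation. Conversely, the
spheres of a triangle meet in two points, one on each side of the cell. By the
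Gabriel property no ball of the cell covers them. The triangle includes a ball of
the last layer, so no other ball comes near. Exactly one of the two points lies
in $\Delta$.
\end{proof}

The next layer bevels the edges and corners of a front.

\begin{lemma}\label{l:round}
If all creases of the front are at most $\varphi$, we can add a layer after which
they are at most $\varphi'$, where $1-\cos\varphi'\le\frac34(1-\cos\varphi)$.
\end{lemma}

\begin{proof}
\emph{The model.} Let $K$ be the tangent cone of $\Omega$ at a corner. It has
apex $0$, faces $F_i$, inward unit normals $n_i$, and unit edge vectors $u_k$
with $u_k\cdot u_l\le0$ for $k\ne l$. Define $o$ by $n_i\cdot o=1$ for all $i$.
Let $f_i=o-n_i$ and $e_k$ be its projections to the faces and to the edge lines.
The two points $f_i$ beside $u_k$ make the same angle $\alpha_k$ with it. The
face angles $\alpha_k+\alpha_l$ are at least $90^\circ$ and total less than
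$360^\circ$, so $\alpha_k<90^\circ$ and $o\cdot u_k>0$. Therefore $o/|o|^2$ is a
convex combination of the $n_i$, which gives
\begin{equation}\label{e:o}
|o|^{-2}\ge(1+2\cos\varphi)/3.
\end{equation}

Fix $\mu>0$ with $\mu<2|e_k|^2$ at all corners of $\Sigma$. Let $\kappa$ be small
and put $\gamma=\kappa^{3/2}$, so that $\kappa^2\ll\gamma\ll\kappa$. We drop
indices and triangulate a face $F$. The sector $f+F$ is filled with triangles
from the closure of $(\kappa/1.1)\mathcal K_1$, with boundary vertices
$f+j\kappa u$ for $j\ge0$. Call all its vertices \emph{inner}. On each edge of
$K$ put the vertices $e+(j+\frac12)\kappa u$. The rest of $F$ consists of two
strips of thin isosceles triangles and two triangles
$(0,\,e+\frac12\kappa u,\,f)$. Give the inner vertices, the edge vertices and the
apex the respective weights
\[
(1-2\gamma)-2\mu\gamma,\qquad (1-2\gamma)|o-e|^2-2\mu\gamma,\qquad
(1-2\gamma)|o|^2-\mu\gamma .
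\]

\emph{Goodness.} The center of a thin triangle lies on its axis, at distance
$(1-\gamma)|f-e|+O(\kappa^2)$ from the edge of $K$. The center of
$(0,\,e+\frac12\kappa u,\,f)$ is
\[
(1-\gamma)f+\frac{\mu\gamma}{2|e|^2}\,e+o(\gamma).
\]
So all triangles are centered, and $\rho\to1$ as $\kappa\to0$. For an edge of
length $O(\kappa)$, the quantity $-L_{ij}$ is of order $\kappa^{-2}$. For any
other edge it is at least of order $\kappa$, whereas $p_ip_j=O(\gamma)$.
By~\eqref{e:inv} the triangles are strictly good. By Lemma~\ref{l:convex}, all
simplices of $F$ are Gabriel among the vertices of $F$.

\emph{Different faces do not interfere.} Put $b=1-\gamma-\mu\gamma/(4|o|^2)$.
The centers of all triangles of $F$ lie in the interior of $bf+F$, and hence so
do the planar power cells of the inner vertices. The three kinds of balls have
radii less than $b$, $b|o-e|$ and $b|o|$, so their closures miss $bo+K$. Divide
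$K$ into the sectors $K_i=\{y+so:y\in F_i,\ s\ge0\}$. Suppose $z=y+so\in K_i$
lies in some closed ball, so that $s<b$. We claim that every vertex $x$ of least
power at $z$ lies in $F_i$.

If $x$ is an inner vertex of $F_j$, then $z=y'+tn_j$ with $0\le t<b$ and $y'$
interior to $bf_j+F_j$. Thus $z=(y'-tf_j)+to$ lies in $K_j$ alone, and $j=i$.
If $x\ne0$ lies on the edge $u_k$ opposite $F_i$, then comparing powers along
that edge gives $z\cdot u_k>b|e_k|$. But $y\cdot u_k\le0$, so
$z\cdot u_k\le s|e_k|<b|e_k|$. This proves the claim.

Applied at the centers of simplices, the claim gives (L1). It also shows that
the spheres through a point of the new front form a simplex of one face. Each
triangle of $F_i$ has an inner vertex, so its spheres meet at exactly one point
of $K$. That point is in $K_i$, and is therefore uncovered. This gives (L2).
The same argument, with the apex or the edges omitted, treats wedges and
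half-spaces.

\emph{The new creases.} The crease between $x$ and $y$ has cosine
$G(x,y)/\sqrt{w_xw_y}$. As $\kappa\to0$ this tends to one of $1$, $1/|o-e|$,
$|o-e|/|o|$ and $1/|o|$. The last is the smallest, and by~\eqref{e:o},
$1-1/|o|\le1-|o|^{-2}\le\frac23(1-\cos\varphi)$. All our estimates are uniform
in the inner triangulation, so we can now fix $\kappa$ to obtain the
factor $\frac34$.

\emph{The curved front.} Apply Lemma~\ref{l:surf}(a) to $\Sigma$, and define the
scale $\eps$ so that the spacing on arcs is $(1+o(1))\kappa\eps$. On each face
choose a smooth vector field that equals the vector $f$ at each corner. Along an
arc with crease $\varphi_0$, let its inward normal component be
$|f-e|=\tan(\varphi_0/2)$, and let its tangential component agree with that of
the adjacent face. Push the triangulation of each face inward by the flow for
time $\eps$. This gives the inner vertices, in rows that are aligned across each
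arc up to $O(\eps^2)$. Put a vertex at each corner, and on each arc midway between
the feet of consecutive row vertices. Use the weights above times $\eps^2$; note
that $|o-e|$ depends only on the arc. Every limit is one of the models just
checked.
\end{proof}

A \emph{collar} is an embedding $\Psi:\Sigma\times[0,r]\to\Omega$ with
$\Psi(z,0)=z$, whose \emph{end} $\Psi(\Sigma\times\{r\})$ is a smooth surface.
Given a smooth positive function $g$, multiply lengths in $\Sigma$ by $g$ and give
$\Sigma\times[0,r]$ the product metric. The collar is \emph{$\eta$-straight} if
all creases are at most $\eta$ and, for some such $g$, the map $g(z_0)\Psi$ is
$(1+\eta)$-bi-Lipschitz near each point $(z_0,s_0)$.

\begin{lemma}\label{l:shell}
There is an absolute constant $\eta>0$ with the following property. Suppose the
front has face angles in $[105^\circ,137^\circ]$ and has an $\eta$-straight
collar. Then we can add a layer whose new front has face angles in the same
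range, and is a graph of arbitrarily small height and slope over the end of the
collar. If the end bounds a small round ball in $\Omega$, we can instead complete
the triangulation of $\Delta$.
\end{lemma}

\begin{proof}
Triangulate $\Sigma$ by Lemma~\ref{l:surf}(b), in the metric scaled by $g$. With
$\eps/2$ as the unit of length, fill $\Sigma\times[0,r]$ with a stack of the slabs
of Lemma~\ref{l:slab}. Here we treat each small triangle as flat, and stretch
heights by a factor $1+o(1)$ so that the stack fits. Map the vertices by $\Psi$.
Add a constant $C$ to the tabulated weights and multiply them by $(\eps/2g)^2$.

As $\eta\to0$, the magnified limits converge, up to scale, to exact stacks over
planar triangulations with edges in $[2,2.4]$. Such stacks fill a half-space or
all of space, and they form a compact family. Their simplices are acute, centered
and Gabriel, by Lemmas~\ref{l:slab} and~\ref{l:convex}. These properties are open
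and do not depend on $C$. So for some absolute $\eta$ they hold in all limits,
and the triangles of $S''$ have angles in $(44^\circ,74^\circ)$. For large $C$,
Lemma~\ref{l:good}(b) gives (L1), and the balls cover the collar.

A limit at the smooth end of the collar is a triangulated half-space. The power
cells of its interior simplices lie inside it. So outside it the power diagram
consists of prisms over the Voronoi diagram of the boundary vertices, which have
equal weights. This gives (L2). As $C\to\infty$, the slope of the new front tends
to zero, and its face angles tend to the supplements of the angles of $S''$.
These lie in $(106^\circ,136^\circ)$. For fixed $C$ the height is $O(\eps)$.

If the end bounds a round ball, count that ball among the old ones before
adjusting the layer; it is disjoint from the others. The vertices of $S''$ then
become orthogonal to it. By Lemma~\ref{l:join} we can join it to every triangle
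of $S''$, and no inner boundary remains.
\end{proof}

We can now solve Problem~\ref{p:poly}.

\begin{theorem}\label{t:three}
Every finite polyhedral complex in $\R^3$ or $S^3$ is refined by a triangulation
whose simplices are good and Gabriel for suitable weights. In particular, every
polyhedron in $\R^3$ has an acute triangulation.
\end{theorem}

\begin{proof}
Start with Lemma~\ref{l:skel} and treat the tetrahedral cells one at a time. By
repeating Lemma~\ref{l:round} we can make the creases as small as we wish.

Next we correct the face angles. Given $\varphi>0$, add a layer from
Lemma~\ref{l:surf}(a) with weights $C\eps^2$. Over a planar front, and for large
$C$, this layer satisfies (L1) and (L2), and its front lies over a Voronoi
diagram. That front has creases less than $\varphi$ and face angles in
$(105^\circ,137^\circ)$. The planar configurations form a compact family, so the
same is true if the preceding creases were small enough. Call the new front
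$\Sigma$.

For a small absolute $\varphi$, this front has an $\eta$-straight collar. To see
this, let $d$ be the least signed distance to one of the balls, so that
$\Sigma=\{d=0\}$ locally. For small $r$, the unit vector $\nabla d$ varies by
$O(\varphi)$ within distance $10r$ of any point of $\Sigma$. Mollifying at scale
$r$ gives a smooth function $h$ with
\[
|h-d|=O(\varphi r),\qquad|\nabla h-\nabla d|=O(\varphi),\qquad
|\nabla^2h|=O(\varphi/r).
\]
Let $\Psi(z,s)$ be the result of flowing from $z$ along $\nabla h/|\nabla h|^2$
for time $s(r-h(z))/r$. Since $d$ increases along the flow, this is a collar, and
it ends on the smooth surface $h=r$. The three estimates make it
$O(\varphi)$-straight, with $g=1$. By Lemma~\ref{l:shell}, we can move the front
arbitrarily close, in height and slope, to this smooth sphere $\Sigma_0$.

By Alexander's theorem, a smooth two-sphere in $\R^3$ bounds a smooth
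ball~\cite{Hat}. So the region between $\Sigma_0$ and a small round sphere
$\Sigma_1$ inside it is diffeomorphic to $S^2\times[0,1]$. Let $t$ be the second
coordinate and $\Sigma_t$ its level sets. For large $k$, the gradient flow of $t$
from $\Sigma_{j/k}$ to $\Sigma_{(j+1)/k}$ is an $(\eta/2)$-straight collar for
every $j$, with $g=|\nabla t|$. It remains $\eta$-straight, after linear
reparametrization of the flow lines, if it starts from a graph of small enough
height and slope over $\Sigma_{j/k}$. Thus $k$ more applications of
Lemma~\ref{l:shell} fill the cell.
\end{proof}

\subsection{Four-dimensional space}

We grow a convex polytope by applying Theorem~\ref{t:three} to its normal fan.

\begin{theorem}\label{t:four}
There is an acute triangulation of $\R^4$. It can be chosen to contain any given
acute $4$-simplex.
\end{theorem}

\begin{proof}
Suppose a simplicial convex $4$-polytope $P$ is triangulated by simplices that
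are good and Gabriel in their vertex set $X$, and that the facets of $P$ are not
subdivided. To start, take the given simplex, choose weights that put its center
inside it, and apply Lemma~\ref{l:good}(b). We extend such a triangulation to
that of an arbitrarily large polytope of the same kind.

For a proper face $\sigma$ of $P$, let $N_\sigma$ be the cone of vectors $v$ for
which $v\cdot x$ attains its maximum over $P$ on all of $\sigma$. It has
dimension $4-\dim\sigma$, and these cones cut $S^3$ into a polyhedral complex
dual to $\partial P$. Refine this complex by Theorem~\ref{t:three}, with vertex
set $Y$. The simplices obtained are good and Gabriel, so they bound a simplicial
convex polytope $Q$ with $0$ in its interior.

Each $y\in Y$ lies in the relative interior of one cone $N_{\sigma(y)}$. Let
$p_y$ be the center of $\sigma(y)$, and for large $R$ put $y_R=p_y+Ry$. For
$x,x'\in X$,
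\[
\pi_x(y_R)-\pi_{x'}(y_R)=\pi_x(p_y)-\pi_{x'}(p_y)+2R\,y\cdot(x'-x).
\]
Hence the points of $X$ with least power at $y_R$ are exactly the vertices of
$\sigma(y)$. Take this least power as the weight of $y_R$. Then $G(x,y_R)\le0$
for all $x\in X$, with equality when $x\in\sigma(y)$.

Divide lengths by $R$ and let $R\to\infty$. Then $y_R$ tends to $y$, with weight
$|y|^2=w_y+1$. By Lemma~\ref{l:good}(b), the faces of $Q$ are strictly good with
these weights, and they are still Gabriel. So for large $R$ the corresponding
simplices $\tau_R$ are good and Gabriel among the points $y_R$. They bound a
simplicial convex polytope $Q_R$, whose interior contains $P$ and any prescribed
ball.

For each $\sigma$ and each maximal simplex $\tau$ of $\partial Q$ in $N_\sigma$,
the set $\sigma\cup\tau_R$ has five points. For $y\in\tau$ we have
$\sigma\subset\sigma(y)$, so by Lemma~\ref{l:join} this set is a good Gabriel
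$4$-simplex, and the old simplices remain Gabriel. Facets pair up as they did for
layers, so the new simplices have boundary $\partial P+\partial Q_R$ modulo~$2$.
Together with the old ones they triangulate $Q_R$.

Repeating this step gives nested polytopes whose interiors exhaust $\R^4$. The
union of their triangulations is locally finite and face to face. It is acute by
Lemma~\ref{l:good}(a).
\end{proof}

Lower dimensions are covered by~\cite{ESU} and the equilateral tiling of the
plane, and higher ones are excluded by~\cite{Kri,KPP}.

\begin{corollary}
The space $\R^n$ has an acute triangulation if and only if $n\le4$.\qed
\end{corollary}

\section{Evaluation of the constructions}\label{s:eval}

Theorems~\ref{t:three} and~\ref{t:four} cannot be extended to higher dimensions:
neither the $4$-cube nor $\R^5$ has an acute triangulation~\cite{KPP}. The angles
in Theorem~\ref{t:four} approach $90^\circ$, but by~\cite{KPP} they must.

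Our meshes are not practical ones. Each layer is much finer than the one before,
and the joins between layers are long and thin. The proof gives no bound on the
number of simplices. It also does not improve the maximum dihedral angle of about
$74.2^\circ$ achieved for $\R^3$ in~\cite{ESU}. The following questions remain.

\begin{enumerate}
\item Is the size of the smallest acute triangulation of a polyhedron bounded in
terms of its number of faces?
\item How slowly can the dihedral angles of an acute triangulation of $\R^4$
approach $90^\circ$, in terms of combinatorial distance from a fixed vertex?
\item Which convex $4$-polytopes have acute triangulations?
\end{enumerate}

\end{document}
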